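\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Pair correlation of small powers]{Poissonian pair correlation of $\alpha n^\theta$ modulo one\\ for $\theta<4/9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

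\begin{abstract}
We prove that the fractional parts of $\alpha n^\theta$ have Poissonian pair correlation for every $\alpha\neq0$ and every $0<\theta<4/9$, extending the range $\theta<43/117$ of Radziwi\l\l\ and Shubin. This follows from an asymptotic count of the integer points near a family of plane curves. The main tool is a twelfth moment estimate for a unipotent flow on the space of affine lattices, proved by combining decoupling with an approximate invariance of orbit segments under cubic shears.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fine-scale statistics of fractional parts}
For $\alpha\ne0$ and $0<\theta<1$, the sequence $\alpha n^\theta$ is uniformly distributed modulo one. A finer question is whether its first $N$ terms resemble independent random points at the scale $1/N$ of their mean spacing. The simplest statistic at this scale is the pair correlation, and it is conjectured to agree with that of random points for every such $\alpha$ and every $\theta\neq1/2$ (see the discussions in \cite{EM,LST,RS}).

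The exponent $1/2$ is special. Elkies and McMullen \cite{EM} showed that the gaps of $\sqrt n$ modulo one are not exponentially distributed, while El-Baz, Marklof and Vinogradov \cite{EMV} showed that the pair correlation is Poissonian once the perfect squares are removed. For each $0<\theta<1$, Rudnick and Technau \cite{RT} obtained Poissonian pair correlation for almost every $\alpha$. For a prescribed $\alpha$, the conjecture was proved by Lutsko, Sourmelidis and Technau \cite{LST} when $\theta<14/41=0.341\ldots$, and by Radziwi\l\l\ and Shubin \cite{RS} when $\theta<43/117=0.367\ldots$. The latter is the widest range that we know of.

We prove the conjecture for $\theta<4/9=0.444\ldots$. Our argument does not reach the exponents $4/9\le\theta<1$.

\subsection{Definitions and notation}
Let $\|x\|$ be the distance from $x$ to the nearest integer, and let $e(x)=e^{2\pi ix}$. A real sequence $(x_n)$ has \emph{Poissonian pair correlation} if for every $s>0$,
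\[
\lim_{N\to\infty}\frac1N\#\Bigl\{(m,n)\colon 1\le m,n\le N,\ m\ne n,\ \|x_m-x_n\|\le\frac sN\Bigr\}=2s.
\]
We write $A\ll B$ or $A=O(B)$ if $|A|$ is at most a constant multiple of $B$, and $A\asymp B$ if $A\ll B\ll A$. The Fourier transform is $\widehat F(l)=\int F(x)e(-l\cdot x)\,dx$. We use the tent function $\Delta(u)=\max(0,1-|u|)$, which has integral one and whose integer translates sum to one.

\subsection{Pair correlation of small powers}

\begin{theorem}\label{thm:main}
For every real $\alpha\neq0$ and every $0<\theta<4/9$, the sequence $(\alpha n^\theta)_{n\ge1}$ has Poissonian pair correlation.
\end{theorem}

The new range includes, for example, the sequences $n^{3/8}$, $n^{2/5}$ and $n^{3/7}$.

\subsection{Integer points near a family of curves}
A close pair in Theorem~\ref{thm:main} is an integer point near one of the curves $\alpha y^\theta-\alpha x^\theta=k$, with $k\in\Z$. These curves are dilates of one another, so at points of equal slope they have different curvatures. We count the integer points near any family with this feature.

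\begin{theorem}\label{thm:curves}
Let $c_0>0$ and $C\ge1$. Suppose that $N,K,H\ge1$ and $\sigma>0$ satisfy
\begin{equation}\label{eq:range}
\begin{gathered}
N^{-1/2+c_0}\le\sigma\le C,\qquad H^2\le\sigma N^{1-c_0},\\
\sigma^2H^{10}\bigl(K^{-1}+(\sigma HN)^{-1/3}\bigr)\le N^{4-c_0}.
\end{gathered}
\end{equation}
Let $\cK$ be a set of at most $CK$ integers. For $k\in\cK$, let $f_k$ be a real $C^3$ function on an interval $I_k$ of length at most $CN$, with
\begin{equation}\label{eq:derivatives}
\frac\sigma C\le|f_k'|\le C\sigma,\qquad \frac{\sigma}{CN}\le f_k''\le\frac{C\sigma}N,\qquad |f_k'''|\le\frac{C\sigma}{N^2}.
\end{equation}
Suppose that for all $k,l\in\cK$, $x\in I_k$ and $x'\in I_l$,
\begin{equation}\label{eq:separation}
|k-l|\le\frac{CK}\sigma\Bigl(|f_k'(x)-f_l'(x')|+N|f_k''(x)-f_l''(x')|\Bigr).
\end{equation}
Then for any arcs $J_k\subset\R/\Z$ with lengths $|J_k|\ge1/H$,
\[
\sum_{k\in\cK}\left|\frac{\#\{m\in I_k\cap\Z\colon f_k(m)\bmod 1\in J_k\}}{|J_k|}-\#(I_k\cap\Z)\right|\ll KN^{-c_1}N,
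\]
where $c_1>0$ depends only on $c_0$, and the implied constant only on $c_0$ and $C$.
\end{theorem}

For a single curve, the theorem reads as follows.

\begin{corollary}\label{cor:single}
Let $f$ be a real $C^3$ function on $[0,N]$ with $f''\asymp N^{-1}$ and $f'''\ll N^{-2}$. For every $\eps>0$ there is $c>0$ such that for all arcs $J\subset\R/\Z$ with $|J|\ge N^{-2/5+\eps}$,
\[
\#\{1\le m\le N\colon f(m)\bmod1\in J\}=\bigl(1+O(N^{-c})\bigr)|J|N.
\]
\end{corollary}

At the lower end of this range the count has order $N^{3/5+\eps}$, the size of Swinnerton-Dyer's upper bound \cite{SD} for the integer points on a dilated $C^3$ curve.

\subsection{The method and its precedents}
We cut each curve into short arcs and replace each arc by a parabola. The arc then becomes an orbit segment of a unipotent flow on the space of affine lattices, the flow that appears in \cite{EM}. A suitable small perturbation of the starting point displaces the segment vertically by any prescribed cubic polynomial in time. Since Haar measure is invariant under these perturbations, the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} gives a twelfth moment bound for integrals along the flow. We apply this bound to small neighbourhoods of the given segments, which overlap little because of \eqref{eq:separation}.

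Cutting into polynomial arcs and comparing the arcs through $\SL_2(\Z)$ is the strategy of Bombieri and Iwaniec \cite{BI}, Iwaniec and Mozzochi \cite{IM}, and Huxley \cite{Hux}. Decoupling entered that method in \cite{Bou,BW,LY}, where it is applied to exponential sums obtained by Poisson summation. Our moment is weighted by the number of nearby lattice points, an idea taken from the refined decoupling inequality of Guth, Iosevich, Ou and Wang \cite{GIOW}. The iteration of a model inequality through many small steps follows Pramanik and Seeger \cite{PS} and Beltran, Hickman and Sogge \cite{BHS}.

Section~\ref{sec:pair} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:single} from Theorem~\ref{thm:curves}. Section~\ref{sec:curves} deduces Theorem~\ref{thm:curves} from the moment estimate, which is proved in Section~\ref{sec:moment}.

\section{Pair correlation}\label{sec:pair}

In this section we assume Theorem~\ref{thm:curves}. Fix $0<\theta<4/9$ and, without loss of generality, $\alpha>0$. Let $N$ be a large real number, and put
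\[
L=N^\theta,\qquad f_k(x)=(x^\theta+k/\alpha)^{1/\theta}-x.
\]

\begin{claim}\label{claim:hyp}
There is $c_0>0$ with the following property. Let $1\le K\ll L$. The functions $-f_k$ with $k\asymp K$, on an interval where $x\asymp N$, satisfy the hypotheses of Theorem~\ref{thm:curves} with $\sigma=K/L$, $H=KN^{c_0}$ and $C\ll1$.
\end{claim}

\begin{proof}
Set $z=k/(\alpha x^\theta)$, so that $z\asymp\sigma\ll1$. Then
\[
f_k'(x)=(1+z)^{1/\theta-1}-1,\qquad f_k''(x)=-(1-\theta)\frac zx(1+z)^{1/\theta-2}.
\]
These formulas and one further differentiation give \eqref{eq:derivatives}. As a function of $\log z$, the quantity $\log f_k'$ has derivative $\asymp1$. Hence $\log z$ is a Lipschitz function of $\log f_k'$. By the second formula, $\log x$ is a Lipschitz function of the pair $(\log f_k',\log|f_k''|)$, and so is $\log k=\log\alpha+\log z+\theta\log x$. This gives \eqref{eq:separation}.

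Finally $\sigma\ge N^{-\theta}$, $H^2/(\sigma N)\ll N^{2\theta-1+2c_0}$, and
\[
\sigma^2H^{10}\bigl(K^{-1}+(\sigma HN)^{-1/3}\bigr)\ll N^{10c_0}\bigl(N^{9\theta}+N^{(29\theta-1)/3}\bigr).
\]
Since $\theta<4/9<13/29$, condition \eqref{eq:range} holds for small $c_0$ and large $N$.
\end{proof}

For $0<\eps<1$ and $s>0$, let $P_{\eps,s}(N)$ be the number of integer pairs with $\eps N\le m<n\le N$ and $\|\alpha n^\theta-\alpha m^\theta\|\le s/N$.

\begin{proposition}\label{prop:bulk}
As $N\to\infty$, we have $P_{\eps,s}(N)\sim s(1-\eps)^2N$.
\end{proposition}

\begin{proof}
For a pair under consideration, let $k$ be the integer nearest to $\alpha n^\theta-\alpha m^\theta$. Since $\alpha n^\theta-\alpha m^\theta\ge\alpha\theta N^{\theta-1}>s/N$, we have $1\le k\le\alpha L+1$. Put
\[
g(a,b)=(a^\theta+b/\alpha)^{1/\theta},\qquad m=Na,\qquad k=Lb.
\]
By the mean value theorem, the condition $|\alpha n^\theta-\alpha m^\theta-k|\le s/N$ says that $n-m-f_k(m)$ lies in an interval with endpoints
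\begin{equation}\label{eq:window}
\pm(1+o(1))\,s\,\partial_bg(a,b)/L,
\end{equation}
uniformly in $m$ and $k$. In that case $n/N=g(a,b)+o(1)$.

By Claim~\ref{claim:hyp} and Theorem~\ref{thm:curves}, the range $K\le k<2K$ contributes
\[
\ll KN(L^{-1}+H^{-1})=NK/L+N^{1-c_0}.
\]
Summing dyadically, the integers $k\le b_0L$ contribute $O(b_0N)+o(N)$, with an implied constant independent of $b_0\in(0,1)$.

The same two results show that for a fixed $W>0$ and a fixed compact rectangle $\Pi\subset(0,\infty)^2$ with sides parallel to the axes,
\[
\#\{(m,k)\colon (m/N,k/L)\in\Pi,\ \|f_k(m)\|\le W/L\}\sim 2W\operatorname{area}(\Pi)N.
\]
Approximate the region $\{a\ge\eps,\ b\ge b_0,\ g\le1\}$ from inside and outside by small rectangles, and bound \eqref{eq:window} above and below on each of them. Letting the mesh and then $b_0$ tend to zero, we obtain
\[
\lim_{N\to\infty}\frac{P_{\eps,s}(N)}N=2s\iint_{a\ge\eps,\ b>0,\ g\le1}\partial_bg\,db\,da=2s\int_\eps^1(1-a)\,da=s(1-\eps)^2.\qedhere
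\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to bound the pairs with a small member. Divide $\R/\Z$ into $\lfloor N/s\rfloor$ equal arcs. For an interval $I$, let $v(I)$ be the vector recording how many of the points $\alpha n^\theta$, $n\in I\cap\Z$, lie in each arc. The arcs have length at most $2s/N$, so for $1\le M\le N$, Proposition~\ref{prop:bulk} gives
\[
\|v([M/2,M])\|_{\ell^2}^2\le M+1+2P_{1/2,2s}(M)\ll M.
\]
A dyadic decomposition now yields $\|v([1,M])\|_{\ell^2}\ll M^{1/2}$.

Two points at distance at most $s/N$ lie in the same arc or in adjacent arcs. By the Cauchy--Schwarz inequality, the number of such pairs with $m\le\eps N$ and $n\le N$ is $O(\eps^{1/2}N)$. The total number of ordered close pairs with $m\neq n$ is therefore $2P_{\eps,s}(N)+O(\eps^{1/2}N)$. Let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:single}]
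After adding an integer multiple of $x$ to $f(x)$, we have $f'\asymp1$. We may assume $\eps<2/5$. Apply Theorem~\ref{thm:curves} to this one curve, with $K=\sigma=1$ and $H=N^{2/5-\eps}$.
\end{proof}

\section{Integer points near curves}\label{sec:curves}

\subsection{A moment estimate on the space of affine lattices}\label{sec:setting}
Let $G=\SL_2(\R)\ltimes\R^2$ act on points $z=(u,v)$ of the plane. Let $\cL=\{g\Z^2\colon g\in G\}$ be the space of affine lattices of covolume one, and let $\mu$ be its $G$-invariant probability measure. Averaging over the translates of each lattice shows that for measurable $F\ge0$,
\begin{equation}\label{eq:siegel}
\int_\cL\sum_{z\in\Lambda}F(z)\,d\mu(\Lambda)=\int_{\R^2}F(z)\,dz.
\end{equation}
Define
\[
d(z)=v-u^2/2,\qquad \varphi_s(u,v)=(u-s,\ v-su+s^2/2).
\]
Then $(\varphi_s)$ is a one-parameter subgroup of $G$, and $d\circ\varphi_s=d$.

Fix $A\ge2$, $B\ge1$, and a Schwartz function $\psi$ with $\widehat\psi$ supported in $\{1/2\le|l|\le2\}$. Let $R$ be sufficiently large in terms of these data, and let $0<\delta\le R$. Write $\lambda(\Lambda)$ for the length of a shortest nonzero vector of $\Lambda-\Lambda$. We define a cutoff and a weighted count of the points near a unit arc of the parabola $d=0$ by
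\begin{align*}
\chi(\Lambda)&=\min\bigl(1,\max(0,R\delta^{-1/2}\lambda(\Lambda)-1)\bigr),\\
\Phi_y(\Lambda)&=\chi(\Lambda)\sum_{z\in\Lambda}\Delta(u)\,\psi\bigl(d(z)/\delta+y\bigr),\qquad y\in\R.
\end{align*}
We also need a slowly varying majorant:
\[
\rho(z)=1+R^{-4}\bigl(|z|^2+|d(z)|/\delta\bigr),\qquad
M(\Lambda)=\delta+\min\Bigl(R^7,\sum_{z\in\Lambda}\rho(z)^{-A}\Bigr).
\]
In the next three statements the implied constants may depend on $A$, $B$ and $\psi$, but not on $R$ or $\delta$.

\begin{lemma}\label{lem:local}
The following hold.
\begin{enumerate}
\item $\int_\cL M^7\,d\mu\ll R^{48}\delta$.
\item $|\Phi_y(\Lambda)|+|\partial_y\Phi_y(\Lambda)|\ll(1+|y|/R)^{2A}M(\Lambda)$ for all $y$ and $\Lambda$.
\item Let $|y|\le2R$ and $0\le\eps\le1/(10R)$. Suppose that $g\in G$ satisfies $|gz-z-(0,\delta y)|\le\eps\delta(1+|z|)$ for all $z$. Then
\[
\Phi_0(g\Lambda)=\Phi_y(\Lambda)+O(\eps R^3M(\Lambda)),
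\]
and $M(g\Lambda)\asymp M(\Lambda)$ with constants depending only on $A$.
\end{enumerate}
\end{lemma}

For $a=(a_0,a_1,a_2,a_3)$ with $|a_2|\le1/2$, define $h_a\in G$ and a cubic $Q_a$ by
\begin{align*}
h_a(u,v)&=\Bigl((1+a_2)u+a_3v+a_1,\ \frac v{1+a_2}+a_0\Bigr),\\
Q_a(s)&=a_0-a_1s-\Bigl(a_2+\frac{a_2}{2+2a_2}\Bigr)s^2-\frac{a_3}2s^3.
\end{align*}

\begin{lemma}\label{lem:shear}
Let $\tau\ge1$ and $b>0$, and suppose that $|a_j|\le b\tau^{-j}$ for $j=1,2,3$. Then for $|s|\le2\tau$,
\[
\varphi_sh_a\varphi_{-s}z=z+(0,Q_a(s))+O\bigl(b\tau^{-1}(1+|z|)\bigr).
\]
\end{lemma}

For an interval $J$ and a bounded measurable function $w$ supported in $J$, put
\[
S_w(\Lambda)=\int w(s)\Phi_0(\varphi_s\Lambda)\,ds,\qquad M_J(\Lambda)=\int_JM(\varphi_s\Lambda)\,ds.
\]

\begin{theorem}\label{thm:moment}
If $1\le|J|\le R^B$ and $|w|\le1$, then
\[
\int_\cL\frac{|S_w|^{12}}{M_J^5}\,d\mu\ll R^{100}\delta|J|.
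\]
\end{theorem}

These three statements are proved in Section~\ref{sec:moment}. We now use them to prove Theorem~\ref{thm:curves}.

\subsection{Reduction to one frequency scale}
We may assume that $N$ is large. Let $\vartheta>0$ be small in terms of $c_0$, and set
\begin{equation}\label{eq:parameters}
R=N^\vartheta,\quad \kappa=R^{-10},\quad \eta=\frac1{RH},\quad X=\Bigl(\frac N\sigma\Bigr)^{1/3},\quad \ell=\Bigl(\frac{\kappa\eta N^2}\sigma\Bigr)^{1/3},\quad \tau=\frac{2C\ell}X.
\end{equation}
Thus $f_k''\asymp X^{-3}$ and $\tau^3\asymp\kappa\eta N$. By \eqref{eq:range}, for small $\vartheta$ we have
\begin{equation}\label{eq:sizes}
R^{10}\le\tau\ll N^{1/3}\ll X\le N^{1/2},\qquad \sigma X\ge R,\qquad \ell\le\eta N/R.
\end{equation}
We take $B=1/\vartheta$, and $A$ large in terms of $\vartheta$. Implied constants may now depend on $c_0$, $C$ and $\vartheta$. The exponent in any factor written $R^{O(1)}$ is absolute.

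Fix an even smooth function $\Xi$, equal to one on $[-1,1]$ and supported in $[-2,2]$, and define $\psi$ by $\widehat\psi(l)=\Xi(l)-\Xi(2l)$. Let $\nu_k$ be the periodic measure on $\R$ with a unit mass at $n-f_k(m)$ for each $m\in I_k\cap\Z$ and $n\in\Z$. Put
\[
U_k=\eta^{-1}\sup_y\nu_k([y,y+\eta]),\qquad \cU=KN+\sum_{k\in\cK}U_k.
\]

\begin{proposition}\label{prop:scale}
If $\eta\le\xi\le R/(CX)$, then for any real numbers $y_k$,
\begin{equation}\label{eq:scale}
\sum_{k\in\cK}\Bigl|\sum_{m\in I_k\cap\Z}\sum_{n\in\Z}\psi\Bigl(\frac{n-f_k(m)-y_k}\xi\Bigr)\Bigr|\ll R^{-1/2}\xi\,\cU.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Fix an even Schwartz function $P\ge0$ of integral one, positive on $[-1,1]$, with $\widehat P$ supported in $[-1,1]$. Write $P_\eta(x)=\eta^{-1}P(x/\eta)$, define $\psi_\xi$ similarly, and let
\[
V_k=\sup_y|\nu_k*P_\eta(y)-\#(I_k\cap\Z)|.
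\]
Positivity gives $U_k\ll N+V_k$.

Let $j_0\ge0$ be the least integer with $2^{j_0}\eta>R/(CX)$. When $\widehat P(\eta h)\ne0$, we have
\[
1=\Xi(2^{j_0}\eta h)+\sum_{0\le j<j_0}\widehat\psi(2^j\eta h).
\]
The Fourier coefficients of $\nu_k$ are $\sum_me(hf_k(m))$, and convolution with $P_\eta$ does not increase the supremum norm. Hence
\[
V_k\ll\sum_{1\le h\ll X/R}\Bigl|\sum_{m\in I_k\cap\Z}e(hf_k(m))\Bigr|+\sum_{0\le j<j_0}\|\nu_k*\psi_{2^j\eta}\|_\infty.
\]
Van der Corput's second derivative test \cite[Theorem 2.2]{GK} states that $\sum_{m\in I}e(F(m))\ll|I|T^{1/2}+T^{-1/2}$ if $|F''|\asymp T\le1$ on $I$. With $T=hX^{-3}$, it bounds the first sum by $O(NR^{-3/2}+X^2)$. This is $O(N/R)$, because $X^2=N/(\sigma X)$. Proposition~\ref{prop:scale} now gives
\[
\sum_kV_k\ll R^{-1/2}(\log N)\,\cU\ll R^{-1/3}\Bigl(KN+\sum_kV_k\Bigr).
\]
For large $N$ we conclude that $\sum_kV_k\ll R^{-1/3}KN$ and $\cU\ll KN$.

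For any bounded interval $J\subset\R$, we have $|1_J-1_J*P_\eta|\ll(1+\operatorname{dist}(\cdot,\partial J)/\eta)^{-2}$. Therefore
\[
\nu_k(J)=|J|\,\#(I_k\cap\Z)+O(|J|V_k+\eta U_k).
\]
Take for $J$ a lift of $-J_k$, divide by $|J_k|\ge R\eta$, and sum over $k$. The theorem follows with $c_1=\vartheta/3$.
\end{proof}

The rest of this section proves Proposition~\ref{prop:scale}. We fix $\xi$ and the $y_k$, and abbreviate
\[
t_{k,m,n}=(n-f_k(m)-y_k)/\xi.
\]
Since $\xi\ge\eta$, we have
\begin{equation}\label{eq:trivial}
\sum_{k,m,n}(1+|t_{k,m,n}|)^{-2}\ll\xi\,\cU.
\end{equation}

\subsection{Slopes near fractions with small denominator}
Put $\lambda_0=(X\xi)^{1/2}/R\le R^{-1/2}$, and fix a sufficiently large constant $C_1$. Call $m\in I_k\cap\Z$ \emph{major} if there are integers $p,r$ with
\begin{equation}\label{eq:major}
1\le r\le C_1\lambda_0X,\qquad |rf_k'(m)-p|\le C_1\lambda_0/X.
\end{equation}

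\begin{claim}\label{claim:major}
For each $k$,
\[
\sum_{m\ \mathrm{major}}\ \sum_n(1+|t_{k,m,n}|)^{-2}\ll R^{-1/2}\xi N.
\]
\end{claim}

\begin{proof}
It suffices to prove this bound, uniformly in $y$, for the number of pairs $(m,n)$ with $m$ major and $|n-f_k(m)-y|\le\xi$. We may take $p$ and $r$ coprime. Since $|f_k'|\asymp\sigma$ and $\lambda_0/X=o(\sigma)$, we have $|p|\asymp\sigma r$. Thus there are $O(\sigma r)$ choices of $p$ for each $r$. Put $V=(\xi X^3)^{1/2}=R\lambda_0X$, so that $r\ll V/R$.

Fix $p,r$, and let $F(x)=r(f_k(x)+y)-px$, so that $F''\asymp rX^{-3}$. The condition $|F'|\le C_1\lambda_0/X$ defines an interval of length $O(\lambda_0X^2/r)$. On it $F$ varies by $O(\lambda_0^2X/r)=O(V/(Rr))$. The integer $j=rn-pm$ satisfies $|j-F(m)|\le r\xi$, and $r\xi\ll(X\xi)^{3/2}/R\le R^{1/2}$. So $j$ takes $O(R^{1/2}+V/(Rr))$ values.

For fixed $j$, the set $\{|F-j|\le r\xi\}$ consists of at most two intervals of length $O(V)$, and $m$ lies in one residue class modulo $r$. This leaves $O(V/r)$ pairs. The total is
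\[
\ll\sum_{1\le r\ll V/R}\sigma r\cdot\frac Vr\Bigl(R^{1/2}+\frac V{Rr}\Bigr)\ll\sigma V^2\bigl(R^{-1/2}+R^{-1}\log N\bigr),
\]
and $\sigma V^2=\xi N$.
\end{proof}

\subsection{Short arcs as orbit segments}
Let $C_2$ be a large constant. Index by $i$ the pairs $(k,x_i)$ with $k\in\cK$, $x_i\in\ell\Z$ and $[x_i-C_2\ell,x_i+C_2\ell]\subset I_k$. There are $O(KN/\ell)$ indices. Put
\[
E_i=\sum_{m,n}\Delta\Bigl(\frac{m-x_i}\ell\Bigr)\psi(t_{k,m,n}).
\]
For each $k$ the tents sum to one, except within $O(\ell)$ of the ends of $I_k$. By \eqref{eq:sizes}, the left side of \eqref{eq:scale} is therefore at most
\begin{equation}\label{eq:ends}
\sum_i|E_i|+O(\xi KN/R).
\end{equation}

Let $\beta_i=f_k'(x_i)$ and $X_i=f_k''(x_i)^{-1/3}\in[X/C,CX]$. Let $\Lambda_i\in\cL$ be the image of $\Z^2$ under
\[
(m,n)\mapsto z=(u,v)=\Bigl(\frac{m-x_i}{X_i},\ X_i\bigl(n-y_k-f_k(x_i)-\beta_i(m-x_i)\bigr)\Bigr).
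\]
If $|u|\le3\tau$, then $|m-x_i|\ll\ell$, and $m\in I_k$ by the choice of $C_2$. As $\sigma N^{-2}\ell^3=\kappa\eta\le\kappa\xi$, Taylor's theorem gives
\begin{equation}\label{eq:taylor}
d(z)=X_i\xi\bigl(t_{k,m,n}+O(\kappa)\bigr),\qquad f_k'(m)=\beta_i+uX_i^{-2}+O(X^{-2}).
\end{equation}
For the second formula we used $\kappa\eta/\ell\ll R/(\tau X^2)\le X^{-2}$.

Divide the indices into $O(1/\kappa)$ classes, in each of which $X_i=(1+O(\kappa))X_*$ for some $X_*\in[X/C,CX]$. For each class we use the notation of Section~\ref{sec:setting} with
\[
\delta=X_*\xi\le R,\qquad w(s)=\Delta(sX_*/\ell),\qquad J=[-\tau,\tau].
\]
The weight $w$ is supported in $[-\tau/2,\tau/2]$ and has Lipschitz constant $O(1/\tau)$. Using the data of the class of $i$, set
\[
S_i=S_w(\Lambda_i),\qquad M_i=M_{[-2\tau,2\tau]}(\Lambda_i).
\]

\begin{claim}\label{claim:compare}
We have $\sum_i|E_i-S_i|\ll R^{-1/2}\xi\,\cU$ and $\sum_iM_i\ll R^9\xi\,\cU$.
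\end{claim}

\begin{proof}
By definition,
\[
S_i=\sum_{z\in\Lambda_i}\psi(d(z)/\delta)\int w(s)\Delta(u-s)\chi(\varphi_s\Lambda_i)\,ds.
\]
Only points with $|u|\le\tau$ contribute to $S_i$ or $E_i$. For these, \eqref{eq:taylor} and $\tau\ge1/\kappa$ give
\begin{gather*}
\psi(d(z)/\delta)=\psi(t_{k,m,n})+O\bigl(\kappa(1+|t_{k,m,n}|)^{-2}\bigr),\\
\int w(s)\Delta(u-s)\,ds=\Delta\Bigl(\frac{m-x_i}\ell\Bigr)+O(\kappa).
\end{gather*}
The differences of points of $\varphi_s\Lambda_i$ are the vectors
\begin{equation}\label{eq:vectors}
\bigl(r/X_i,\ X_i(p-r\beta_i-rsX_i^{-2})\bigr),\qquad p,r\in\Z.
\end{equation}
Suppose that $\chi(\varphi_s\Lambda_i)<1$ for some $s$ with $|s-u|\le1$. Then a nonzero vector \eqref{eq:vectors} has length $O(\lambda_0)$. It has $r\ne0$, and \eqref{eq:taylor} shows that $m$ is major if $C_1$ was chosen large enough. Each pair $(k,m)$ occurs for $O(1)$ indices $i$, so the first assertion follows from \eqref{eq:trivial} and Claim~\ref{claim:major}.

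By \eqref{eq:vectors}, $\lambda(\varphi_s\Lambda_i)\gg1/N$, and so $\sum_{z\in\varphi_s\Lambda_i}\rho(z)^{-2}\ll R^4N^2$. Since $\delta\gg1/N$ and $A$ is large, the points with $\rho>R^2$ contribute at most $\delta$ to $M(\varphi_s\Lambda_i)$. If $\rho(\varphi_sz)\le R^2$, then $|u-s|\le R^3$ and $|d(z)|\le R^6\delta$. Hence
\[
M_i\ll\delta\tau+R^3\,\#\{z\in\Lambda_i\colon|u|\le3\tau,\ |d(z)|\le R^6\delta\}.
\]
The points counted here have $|m-x_i|\ll\ell$ and $t_{k,m,n}\ll R^6$. Summing over $i$, and using $\delta\tau\asymp\xi\ell$ and the definition of $U_k$, gives the second assertion.
\end{proof}

\subsection{Neighbourhoods of the orbit segments}
Fix a class, and let $\cI$ be the set of its indices with $S_i\ne0$. Put $\delta_0=X\eta\ll\delta$, and
\[
\cB=\{\varphi_th_a\colon|t|\le\kappa\tau,\ |a_j|\le\kappa\delta_0\tau^{-j}\text{ for }0\le j\le3\}\subset G.
\]
The linear part of $\varphi_th_a$ is
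\begin{equation}\label{eq:linear}
\begin{pmatrix}1&0\\-t&1\end{pmatrix}\begin{pmatrix}1+a_2&a_3\\0&(1+a_2)^{-1}\end{pmatrix},
\end{equation}
and its translation part is $\varphi_t(a_1,a_0)$. On $\cB$, Haar measure is thus comparable to Lebesgue measure in $(t,a)$, so
\begin{equation}\label{eq:volume}
|\cB|\asymp\kappa^5\delta_0^4\tau^{-5}.
\end{equation}

For $g=\varphi_th_a\in\cB$ we have $S_w(g\Lambda)=\int w(s-t)\Phi_0(\varphi_sh_a\Lambda)\,ds$. By Lemma~\ref{lem:shear}, part (3) of Lemma~\ref{lem:local} applies to $\varphi_sh_a\varphi_{-s}$ for $|s|\le2\tau$, with $y\ll\kappa$ and $\eps\ll\kappa/\tau$. Together with part (2) and the Lipschitz bound on $w$, this gives
\begin{equation}\label{eq:stable}
S_w(g\Lambda_i)=S_i+O(\kappa M_i),\qquad M_J(g\Lambda_i)\ll M_i\qquad(g\in\cB).
\end{equation}

\begin{claim}\label{claim:overlap}
Every $\Lambda\in\cL$ has $O(\cN)$ representations $\Lambda=g\Lambda_i$ with $i\in\cI$ and $g\in\cB$, where
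\[
\cN=\kappa^{-4}\sigma^{-1}(1+K\delta_0\tau^{-2}).
\]
\end{claim}

\begin{proof}
We first show that a representation is determined by $i$ and the linear part of $g$. The linear part determines $t,a_2,a_3$. Two different choices of $(a_0,a_1)$ would give a nonzero vector $(u,v)\in\Lambda_i-\Lambda_i$ with $u\ll\kappa\delta_0/\tau$ and $v\ll\kappa\delta_0$. Then $\lambda(\varphi_s\Lambda_i)\ll\kappa\delta=o(\delta^{1/2}/R)$ for all $s\in J$. The cutoff $\chi$ would vanish along this segment, contradicting $S_i\ne0$.

Now fix one representation $(i,g)$, and let $(i',g')$ be any other. By \eqref{eq:linear}, the linear part $T$ of $g'^{-1}g$ satisfies
\[
T_{11},T_{22}=1+O(\delta_0\tau^{-2}),\qquad T_{12}\ll\delta_0\tau^{-3},\qquad T_{21}\ll\tau.
\]
Since $T$ maps $\Lambda_i-\Lambda_i$ onto $\Lambda_{i'}-\Lambda_{i'}$, there is $\gamma\in\SL_2(\Z)$ with
\begin{equation}\label{eq:gamma}
\begin{pmatrix}1&0\\-\beta_{i'}&1\end{pmatrix}\gamma\begin{pmatrix}1&0\\ \beta_i&1\end{pmatrix}
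=\begin{pmatrix}T_{11}X_{i'}/X_i&T_{12}X_iX_{i'}\\ T_{21}/(X_iX_{i'})&T_{22}X_i/X_{i'}\end{pmatrix}.
\end{equation}
The pair $(i',\gamma)$ determines the linear part of $g'$, so it suffices to count these pairs.

The upper right entry in \eqref{eq:gamma} is $O(X^2\delta_0\tau^{-3})=O(1/(\kappa\sigma))$, and the other entries are $O(1)$. As $\beta_i,\beta_{i'}\ll\sigma\ll1$, we get $\gamma_{12}\ll1/(\kappa\sigma)$, while the other entries of $\gamma$ are $O(1/\kappa)$. So there are $O(\kappa^{-4}\sigma^{-1})$ choices of $\gamma$.

Fix $\gamma$. The first column of \eqref{eq:gamma} reads
\[
\gamma_{11}+\beta_i\gamma_{12}=\bigl(1+O(\delta_0\tau^{-2})\bigr)\frac{X_{i'}}{X_i},\qquad
\beta_{i'}=\frac{\gamma_{21}+\beta_i\gamma_{22}}{\gamma_{11}+\beta_i\gamma_{12}}+O(\tau X^{-2}).
\]
Let $k'$ be the curve belonging to $i'$. These relations determine $f_{k'}''(x_{i'})$ up to a factor $1+O(\delta_0\tau^{-2})$. They determine $f_{k'}'(x_{i'})$ up to an error $O(\tau X^{-2})$, and $\tau X^{-2}\asymp\kappa\sigma\delta_0\tau^{-2}$. By \eqref{eq:separation}, there are $O(1+K\delta_0\tau^{-2})$ choices of $k'$. For each of them, $f_{k'}''\asymp X^{-3}$ confines $x_{i'}$ to an interval of length $O(\tau X)=O(\ell)$, leaving $O(1)$ choices of $i'$.
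\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
For the fixed class, let $\Omega=|S_w|^{12}M_J^{-5}$. The map $g\mapsto g\Lambda_i$ locally carries a suitably normalized Haar measure on $G$ to $\mu$. Claim~\ref{claim:overlap} and Theorem~\ref{thm:moment} therefore give
\[
\int_\cB\sum_{i\in\cI}\Omega(g\Lambda_i)\,dg\ll\cN\int_\cL\Omega\,d\mu\ll\cN R^{100}\delta\tau.
\]
Choose $g\in\cB$ at which the sum is at most its average. We have $\#\cI\ll KN/\ell\ll\xi\,\cU/(\delta\tau)$. By H\"older's inequality, \eqref{eq:stable} and Claim~\ref{claim:compare},
\begin{align*}
\sum_{i\in\cI}|S_w(g\Lambda_i)|
&\ll\Bigl(\sum_{i\in\cI}\Omega(g\Lambda_i)\Bigr)^{1/12}\Bigl(\sum_{i\in\cI}M_i\Bigr)^{5/12}(\#\cI)^{1/2}\\
&\ll R^{O(1)}\xi\,\cU\left(\frac{\cN}{|\cB|\,\xi\,\cU\,(\delta\tau)^5}\right)^{1/12}.
\end{align*}
Now $\xi\,\cU\ge\eta KN$ and $\delta\gg\delta_0$. Also $\delta_0^9=N^3\sigma^{-3}\eta^9$ and $\delta_0\tau^{-2}\asymp\kappa^{-2/3}(\eta/(\sigma N))^{1/3}$. By \eqref{eq:volume} and \eqref{eq:range}, the last bracket is
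\[
\ll\frac{\cN}{\kappa^5\delta_0^9\eta KN}\ll R^{O(1)}\frac{\sigma^2H^{10}}{N^4}\Bigl(\frac1K+\frac1{(\sigma HN)^{1/3}}\Bigr)\le R^{O(1)}N^{-c_0}.
\]
Using \eqref{eq:stable} again and summing over the $O(1/\kappa)$ classes, we find
\[
\sum_i|S_i|\ll\kappa\sum_iM_i+R^{O(1)}N^{-c_0/12}\xi\,\cU\ll R^{-1}\xi\,\cU,
\]
provided that $\vartheta$ is small enough in terms of $c_0$. With \eqref{eq:ends} and Claim~\ref{claim:compare}, this proves \eqref{eq:scale}.
\end{proof}

\section{The moment estimate}\label{sec:moment}

We return to the setting of Section~\ref{sec:setting}.

\subsection{Small perturbations}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Integrating in the coordinates $(u,d)$ gives $\int\rho^{-A}\,dz\ll R^6\delta$. By \eqref{eq:siegel}, $\int M\,d\mu\ll R^6\delta$. Since $M\le2R^7$, this proves (1).

Next we show that
\begin{equation}\label{eq:majorant}
\sum_{z\in\Lambda}\rho(z)^{-A}\ll M(\Lambda)\qquad\text{if }\lambda(\Lambda)\ge\frac{\delta^{1/2}}{2R}.
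\end{equation}
For $r\ge1$, consider the set $\{|z|\le r,\ |d(z)|\le r^2\delta\}$. It meets a line with unit direction $(e_1,e_2)$ in at most two segments, each of length $O(r^2\delta^{1/2})$. Indeed, if $|e_1|\ge1/(4r)$, the second derivative of $d$ along the line has size at least $1/(16r^2)$. Otherwise the first derivative has size $|e_2-ue_1|\ge1/2$ in the disc, and the length is $O(\min(r^2\delta,r))$.

The points of $\Lambda$ lie, with spacing $\lambda(\Lambda)$, on parallel lines at distance $1/\lambda(\Lambda)\gg1$ from each other. So our set contains $O(r(1+r^2\delta^{1/2}/\lambda(\Lambda)))=O(r^3R)$ of them. Taking $r=2^jR^2$, we see that $O(8^jR^7)$ points have $\rho\le4^j$. As $A\ge2$, the sum in \eqref{eq:majorant} is $O(R^7)$, which proves \eqref{eq:majorant}.

Let $|u|\le1$ and $t=d(z)/\delta+y$. Since $\delta\le R$,
\begin{equation}\label{eq:rho}
|z|\ll1+R(|t|+|y|),\qquad \rho(z)\ll(1+|t|)^2(1+|y|/R)^2.
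\end{equation}
Part (2) follows from \eqref{eq:majorant}, \eqref{eq:rho} and the rapid decay of $\psi$ and $\psi'$.

For (3), write $gz=hz+(0,\delta y)$, so that $|hz-z|\le\eps\delta(1+|z|)\le(1+|z|)/10$. For $z'$ on the segment from $z$ to $hz$, we have $1+|z'|\asymp1+|z|$ and $|d(z')-d(z)|\ll\delta(1+|z|)^2$. Hence $\rho(z')\asymp\rho(z)$. Translation by $(0,\delta y)$ changes $|z|$ by at most $2R^2$ and $d/\delta$ by at most $2R$. So $\rho(gz)\asymp\rho(z)$ with absolute constants, and $M(g\Lambda)\asymp M(\Lambda)$ as stated.

Let $F(z)=\Delta(u)\psi(d(z)/\delta+y)$, so that $\Phi_0(g\Lambda)=\chi(g\Lambda)\sum_{z\in\Lambda}F(hz)$. Parametrize the segment from $z$ to $hz$ by $[0,1]$. The derivative of $F$ along it vanishes at points $z'=(u',v')$ with $|u'|>1$. Elsewhere, with $t'=d(z')/\delta+y$, it is almost everywhere
\[
\ll\eps\delta(1+|z'|)(1+\delta^{-1})(1+|t'|)^{-2A-1}\ll\eps R^3\rho(z)^{-A},
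\]
by \eqref{eq:rho}. Thus $F(hz)-F(z)\ll\eps R^3\rho(z)^{-A}$. Finally, $|\lambda(g\Lambda)/\lambda(\Lambda)-1|\le\eps\delta$. So $\chi(g\Lambda)-\chi(\Lambda)\ll\eps R$, and both cutoffs vanish unless $\lambda(\Lambda)\ge\delta^{1/2}/(2R)$. Summing over $z$ and using \eqref{eq:majorant} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shear}]
Put $a_2'=a_2/(1+a_2)$. Since $\varphi_{-s}(u,v)=(u+s,v+su+s^2/2)$, direct substitution gives $\varphi_sh_a\varphi_{-s}z=z+(Z_1,Z_2)$, where
\begin{align*}
Z_1&=(a_1+a_2s+a_3s^2/2)+(a_2+a_3s)u+a_3v,\\
Z_2&=a_0-a_2'(v+su+s^2/2)-sZ_1\\
&=Q_a(s)-\bigl((a_2+a_2')s+a_3s^2\bigr)u-(a_2'+a_3s)v.
\end{align*}
Apart from $Q_a(s)$, every coefficient of $Z_1$ and $Z_2$ is $O(b/\tau)$.
\end{proof}

\subsection{Induction on the length of the segment}
Let $\Gamma(t)=(t,t^2,t^3)$. We use decoupling for this curve in its Fourier support form; see also \cite{GLYZ}.

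\begin{theorem}[Bourgain, Demeter and Guth \cite{BDG}]\label{thm:BDG}
For every $\eps>0$ there is $C_\eps$ with the following property. Let $D$ be a positive integer. For $1\le j\le D$, let $F_j\in L^1(\R^3)\cap L^{12}(\R^3)$ have Fourier support in the $10D^{-3}$-neighbourhood of $\Gamma([(j-1)/D,j/D])$. Then
\[
\Bigl\|\sum_jF_j\Bigr\|_{12}^{12}\le C_\eps D^\eps\Bigl(\sum_j\|F_j\|_{12}^2\Bigr)^6.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Let $\eps=1/(2B)$, and let $D$ be a large integer, to be chosen in terms of $A$ and $B$ only. By a partition of unity and the triangle inequality, we may assume that $\widehat\psi$ is supported within $D^{-3}$ of a number $l_0$ with $1/2\le|l_0|\le2$. This changes the final estimate by a constant factor. We may also assume $R\ge D^3$. Below, $C'$ denotes constants depending only on $A$ and $B$, whereas $O$-terms may depend on $D$ and $\psi$ as well.

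Let $\cA(\tau)$ be the supremum of $\int|S_w|^{12}M_J^{-5}\,d\mu$ over intervals $J$ of length $\tau$ and weights $|w|\le1_J$. By Lemma~\ref{lem:local}, $S_w\ll M_J$. Hence H\"older's inequality and the invariance of $\mu$ give
\begin{equation}\label{eq:base}
\cA(\tau)\ll\int M_{[0,\tau]}^7\,d\mu\ll\tau^7R^{48}\delta.
\end{equation}
We claim that for $R^3\le\tau\le R^B$,
\begin{equation}\label{eq:recursion}
\cA(\tau)\le C'D^{1+\eps}\cA(\tau/D)+O(R^{96}\delta).
\end{equation}

By invariance we may take $J=[0,\tau]$. Divide it into consecutive intervals $J_1,\dots,J_D$ of equal length, and let $w_j=w1_{J_j}$. For $q\in\R^3$ put
\[
F_j(q,\Lambda)=\int w_j(s)\,\Phi_{q\cdot\Gamma(s/\tau)}(\varphi_s\Lambda)\,ds.
\]
If $|q|\le R$, there is $a=a(q)$ with $Q_a(s)=\delta\,q\cdot\Gamma(s/\tau)$ and $a_j\ll\delta R\tau^{-j}$; the equation for $a_2$ is solvable because $\delta R\tau^{-2}\le R^{-4}$. Lemmas~\ref{lem:shear} and~\ref{lem:local}(3) then show that
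\begin{equation}\label{eq:invariance}
\begin{gathered}
S_{w_j}(h_{a(q)}\Lambda)=F_j(q,\Lambda)+O\bigl(R^4\tau^{-1}M_{J_j}(\Lambda)\bigr),\\
M_{J_j}(\Lambda)/C'\le M_{J_j}(h_{a(q)}\Lambda)\le C'M_{J_j}(\Lambda).
\end{gathered}
\end{equation}
These relations can be summed over $j$. In either form, by \eqref{eq:base}, the error term contributes $O(R^{48}\tau^{-12}\cdot\tau^7R^{48}\delta)=O(R^{96}\delta)$ to the weighted twelfth moment.

Fix a Schwartz function $\omega_0$ on $\R^3$ with Fourier support in the unit ball and $|\omega_0|\ge1$ on the unit ball, and put $\omega(q)=\omega_0(q/D^3)$. Since $h_{a(q)}$ preserves $\mu$, averaging over $|q|\le D^3$ and using \eqref{eq:invariance} gives
\begin{equation}\label{eq:average}
\int\frac{|S_w|^{12}}{M_J^5}\,d\mu\le\frac{C'}{D^9}\int\frac{\bigl\|\sum_j\omega F_j(\cdot,\Lambda)\bigr\|_{12}^{12}}{M_J(\Lambda)^5}\,d\mu(\Lambda)+O(R^{96}\delta).
\end{equation}

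For fixed $\Lambda$, the function $F_j$ is a superposition of functions $q\mapsto\psi(c+q\cdot\Gamma(t))$ with $t\in[(j-1)/D,j/D]$. By the proof of Lemma~\ref{lem:local}(2), this superposition converges absolutely, with polynomial growth in $q$. The Fourier support of $\omega F_j$ therefore lies within $3D^{-3}$ of $l_0\Gamma([(j-1)/D,j/D])$. After rescaling by $l_0$, Theorem~\ref{thm:BDG} applies. Since $M_J=\sum_jM_{J_j}$, H\"older's inequality then gives
\begin{equation}\label{eq:decouple}
\Bigl\|\sum_j\omega F_j\Bigr\|_{12}^{12}\le C'D^\eps\Bigl(\sum_j\|\omega F_j\|_{12}^2\Bigr)^6\le C'D^\eps M_J^5\sum_j\frac{\|\omega F_j\|_{12}^{12}}{M_{J_j}^5}.
\end{equation}

We now undo the perturbation on each subinterval. For $|q|\le R$, \eqref{eq:invariance} and the invariance of $\mu$ give
\[
\int\frac{|F_j(q,\Lambda)|^{12}}{M_{J_j}(\Lambda)^5}\,d\mu(\Lambda)\le C'\cA(\tau/D)+O(R^{96}\delta).
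\]
For $|q|>R$, the same integral is $O(|q|^{24A}\tau^7R^{48}\delta)$, by Lemma~\ref{lem:local}(2) and \eqref{eq:base}. As $\omega$ decays rapidly and $\tau\le R^B$, this range contributes $O(R^{48}\delta)$ after integration against $|\omega(q)|^{12}\,dq$. Moreover $D^{-9}\int|\omega|^{12}$ is an absolute constant. Inserting \eqref{eq:decouple} into \eqref{eq:average} thus proves \eqref{eq:recursion}.

Choose $D$ so that the constant in \eqref{eq:recursion} satisfies $C'\le D^\eps$. Iterate \eqref{eq:recursion} until the length falls below $R^3$, where \eqref{eq:base} gives the bound $O(R^{69}\delta)$. For $1\le\tau\le R^B$ we obtain
\[
\cA(\tau)\ll R^{96}\delta\,\tau^{1+2\eps}\le R^{97}\delta\tau.\qedhere
\]
\end{proof}

\end{document}
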